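\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cc}{\mathbf{c}}

\title{Non-Uniqueness in Sound-Hard Inverse Scattering:\\
Arbitrarily Many Plane Waves and Arbitrarily Small Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no finite set of plane waves at a fixed frequency determines all sound-hard obstacles in $\R^3$, whatever a priori bound is imposed on their size. Given a wave number, a ball and finitely many incident directions, we construct two different smooth obstacles in the ball, with connected exteriors, whose far-field patterns agree for all these directions. Thus the Colton--Sleeman theorem has no analogue for the Neumann condition. The proof has three ingredients. 1) Two families of rings are placed on the two sides of a torus, so that a wave oscillating across one family can be cancelled on the torus by exponentially small sources. 2) Successive corrugations of the rings make any finite number of fields satisfy the Neumann condition on the rings and on the torus at once. 3) A core of resonant cavities replaces the sources that remain inside the torus.
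\end{abstract}

\section{Introduction}

The subject of this paper is the number of incident plane waves needed to identify a sound-hard obstacle at a fixed frequency. Accounts of this classical question can be found in \cite{CK,CK2}.

By an \emph{obstacle} we mean a bounded open set $D\subset\R^3$ with $C^\infty$ boundary such that $\R^3\backslash\overline D$ is connected. It may have several components. Let $k>0$ and $d\in\mathbb S^2$. If $D$ is sound-hard, the total field $u=e^{ikd\cdot X}+u^s$ is the unique solution to
\begin{equation}\label{eq:scat}
\begin{cases}
\Delta u+k^2u=0&\text{in }\R^3\backslash\overline D,\\
\partial_\nu u=0&\text{on }\partial D,\\
|X|\,(\partial_{|X|}u^s-iku^s)\to0&\text{as }|X|\to\infty .
\end{cases}
\end{equation}
Throughout, a \emph{solution} is a solution of this Helmholtz equation, and it is \emph{outgoing} if it satisfies the last condition in \eqref{eq:scat}. The far-field pattern is defined by
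\[
u^s(X)=\frac{e^{ik|X|}}{|X|}\,u_\infty\Big(\frac X{|X|},d;D\Big)+O(|X|^{-2}).
\]

\begin{defin}
Two sound-hard obstacles $D_1,D_2$ are \emph{indistinguishable} for the directions $d_1,\dots,d_N$ if $u_\infty(\cdot,d_j;D_1)=u_\infty(\cdot,d_j;D_2)$ on $\mathbb S^2$ for $j=1,\dots,N$.
\end{defin}

For sound-soft obstacles, Schiffer's argument gives uniqueness from any infinite set of directions. Colton and Sleeman \cite{CS} proved that finitely many directions suffice if the obstacle lies in a known ball of radius $R$, and that one suffices if $kR<\pi$; see \cite{Gin,SU} for refinements. These proofs count Dirichlet eigenvalues of the region between two candidates. They do not carry over to the Neumann condition, where the eigenvalues are not monotone in the domain; see \cite{CK,Liu}. For sound-hard obstacles, Kirsch and Kress \cite{KK} proved uniqueness from all directions. Finitely many directions are known to suffice in special classes, notably for polyhedral scatterers \cite{LZ,EY}. To our knowledge, it has remained open whether finitely many directions suffice for general sound-hard obstacles, even under a bound on the size.

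The sound-soft problem with a \emph{single} wave has recently been answered in the negative. Wu and Yang \cite{WY1} construct obstacles $M\cup K$ and $M\cup O$, with $K\Subset O$, such that the total field of the first one vanishes on $\partial O$. Planar examples are also given in \cite{Pl}, and related single-wave results for media and impedance obstacles are in \cite{WY2,Imp}. The construction in \cite{WY1} solves a determined system: the real and imaginary parts of one field give two equations for two unknown surfaces. Its authors ask whether two obstacles can agree for two nonparallel directions, or for arbitrarily many, and whether a finite set of directions chosen in advance can distinguish every pair \cite[Section 7]{WY1}. With $N$ waves there are $2N$ equations on the common surface, and the system is formally overdetermined.

In this work we settle the sound-hard problem in $\R^3$. For every $k$, every ball and every finite set of directions, the ball contains two different indistinguishable obstacles. One of them can be taken arbitrarily close in $C^\infty$ to a fixed analytic obstacle which does not depend on the directions or on their number. The precise statement is Theorem~\ref{thm:main}. By the Colton--Sleeman theorem, the same statement is false for sound-soft obstacles.

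As in \cite{WY1}, our two obstacles share some components, and all the total fields of the smaller one satisfy the boundary condition on a closed surface, here a torus $\Gamma$. The overdetermination is overcome as follows. First, the decay of a rapidly oscillating wave away from $\Gamma$ depends on its direction, and does so differently on the two sides. This lets us place rings near $\Gamma$ whose corrugations in certain directions have, to first order, no effect on $\Gamma$ that cannot be cheaply undone. Second, the quadratic effect of such corrugations is a tangential differential operator, and by combining several of them we can prescribe a symmetric operator of any order. This supplies as many unknown functions as there are equations. The corrugations are superposed in the manner of Nash \cite{Nash} and K\"all\'en \cite{Kal}, and the linear equation at each stage is solved algebraically, an idea of Gromov \cite{Gro}. Finally, the fields are made source-free by a system of Helmholtz resonators. For other uses of resonators and thin connections to produce effective and nonlocal laws, see \cite{LS,CES}.

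Section~\ref{sec:gen} describes the geometry and states the main theorem. Section~\ref{sec:fields} studies the fields that satisfy the Neumann condition on $\Gamma$. Section~\ref{sec:corr} contains the corrugation step. In Section~\ref{sec:core} we build the resonators and conclude.

\section{General construction of the obstacles}\label{sec:gen}

We write $\Phi(X,y)=e^{ik|X-y|}/(4\pi|X-y|)$, and $\Phi\sigma$ for the outgoing field of a source $\sigma$.

\subsection{The torus and the rings}

Put $r=\pi/4+s$ and use the toroidal coordinates
\[
X(s,\theta,\varphi)=\Omega\,(\cos r\cos\theta,\ \cos r\sin\theta,\ \sin r\sin\varphi),\qquad
\Omega=\frac{\varepsilon}{1-\sin r\cos\varphi},
\]
which come from the stereographic projection of $\mathbb S^3$. The Euclidean metric is $\Omega^2(ds^2+\cos^2r\,d\theta^2+\sin^2r\,d\varphi^2)$. The set $O=\{s<0\}$ is a solid torus of revolution, and $\Gamma=\partial O$. Given a ball $B$, which we may centre at the origin, we fix $\varepsilon$ so small that $\{s\le\pi/12\}\subset B$ and $k^2$ is below the first positive Neumann eigenvalue of $O$.

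Let $g_z$ be the shift by $z$ of either $\theta$ or $\varphi$. It is a M\"obius map, and
\begin{equation}\label{eq:mob}
(g_zX-g_zX')^2=\lambda_z(X)\lambda_z(X')\,(X-X')^2,\qquad \lambda_z=(\Omega\circ g_z)/\Omega .
\end{equation}
We fix $t_0>0$ such that, near $\{|s|\le\pi/12\}$, these expressions are holomorphic for $|\Im z|\le t_0$, with $\lambda_z\ne0$ and $|\arg\lambda_z|<\pi/8$.

With $\mathfrak m=(\Omega\sin r\cos r)^{-1/2}$ we have
\begin{equation}\label{eq:conj}
\Omega^2\mathfrak m^{-1}(\Delta+k^2)\,\mathfrak m=\partial_s^2+\cos^{-2}r\,\partial_\theta^2+\sin^{-2}r\,\partial_\varphi^2+V
\end{equation}
with $V$ real analytic. We measure normal derivatives on $\Gamma$ by $Tv=\mathfrak m^{-1}\partial_sv|_{s=0}$. If $a_0\in(0,\pi/12)$ is small, the following holds.
\begin{itemize}
\item[(E)] For every trigonometric polynomial $f(\theta,\varphi)$, the outgoing solution in $\{s>0\}$ with $Tv=f$ extends as a solution to $\{s>-a_0\}$.
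\end{itemize}
Indeed, let $f$ range over the Banach space of bounded holomorphic functions on a fixed complex neighbourhood of the torus. Each solution extends across $\Gamma$ by analytic boundary regularity \cite{MN}, and Baire's theorem makes the width of the extension uniform. We fix $a_0$ satisfying (E) and one more smallness condition, given in the proof of Lemma~\ref{lem:trace}, and we put $a=a_0/8$.

For $n\in\R^2$ let
\[
\lambda(s,n)=\Big(\frac{n_1^2}{\cos^2r}+\frac{n_2^2}{\sin^2r}\Big)^{1/2},\qquad
\tau(s,n)=\Big|\int_0^s\lambda(s',n)\,ds'\Big|,\qquad\tau_\pm(n)=\tau(\pm a,n).
\]
The basic fact is that $\tau_+>\tau_-$ at $n=(1,0)$, whereas $\tau_->\tau_+$ at $n=(0,1)$. Hence, by homogeneity and compactness, there is $\kappa\in(0,a)$ such that the weights $\omega_j(n)=\min(\tau_+,\tau_-)(n)+j\kappa|n|$ satisfy
\begin{equation}\label{eq:weights}
\omega_3\le\tau_++t_0|n_2|,\qquad\omega_3\le\tau_-+t_0|n_1|,\qquad\omega_3\le\tau(\pm2a,\cdot).
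\end{equation}
Fix $a<a''<a'<2a$ with $\tau(\pm a',n)\le\tau_\pm(n)+\kappa|n|/2$, and write $(a'',4a)=(s_1-s_2,s_1+s_2)$. For a large integer $P$, chosen in Lemma~\ref{lem:rep}, the \emph{outer} and \emph{inner rings} are, respectively,
\[
\Big\{\frac{(s-s_1)^2}{s_2^2}+(P\theta-2\pi j)^2<1\Big\},\qquad
\Big\{\frac{(s+s_1)^2}{s_2^2}+(P\varphi-2\pi j)^2<1\Big\},\qquad j=1,\dots,P .
\]
They are solid tori with disjoint closures. Let $S^0=\bigcup_iS^0_i$ be the union of their boundaries. On each $S_i^0$ we use coordinates $x\in(\R/2\pi\Z)^2$, where $x_1$ is the angle on the elliptic cross-section, $x_2=\varphi$ on outer rings, and $x_2=\theta$ on inner rings. Each ring is invariant under the shift of $x_2$. The normal $\nu$ points out of the rings. Let $D^0$ be the union of $O$ and the outer rings. It depends only on $k$ and $B$.

\begin{thm}\label{thm:main}
Let $k>0$, let $B\subset\R^3$ be a ball, and let $d_1,\dots,d_N\in\mathbb S^2$ be any distinct directions. There exist sound-hard obstacles $D_1\subset D_2\Subset B$ which are indistinguishable for $d_1,\dots,d_N$, and such that $D_2\backslash D_1$ contains the shell $\{-a<s<0\}$. Moreover, $D_2$ can be chosen in any $C^\infty$ neighbourhood of $D^0$.
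\end{thm}

We fix a closed ball $K\subset\{s<-a_0\}$, with boundary $\Sigma$ and outward normal $\nu$. The obstacle $D_1$ will consist of all the rings, slightly deformed, and of a \emph{core} inside $K$. Then $D_2=D_1\cup O$.

\subsection{Admissible fields}

From now on $S=\bigcup_iS_i$ is a normal graph over $S^0$ with a small smooth height function $H$. It inherits the coordinates $x$. ``Outside $S$'' means outside all the deformed rings.

\begin{defin}
A \emph{correction} is an outgoing solution $w$ outside $S$ and $K$, smooth up to $S$ and of class $H^1$ up to $\Sigma$, such that $\partial_\nu w=0$ on $\Gamma$. A field $u=(u_1,\dots,u_N)$ is \emph{admissible} if each $u_j$ has the same properties, except that it is $u_j-e^{ikd_j\cdot X}$ which is outgoing.
\end{defin}

We identify $\mathbb C^N$ with $\R^{2N}$ and denote the real components of $u$ by $u^\alpha$. With $u\wedge v=uv^T-vu^T$, the \emph{flux} of $u$ through the $i$-th ring is the antisymmetric matrix
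\[
\mathfrak F_i(u)=\int_{S_i}u\wedge\partial_\nu u .
\]
By Green's formula it is unchanged when $S_i$ is deformed within the domain of $u$.

A \emph{law} on $\Sigma$ is a pair $(c_0,\mathcal A)$, where $c_0\in\R$ and $\mathcal A:H^{-1/2}(\Sigma)\to H^{1/2}(\Sigma)$ is real, symmetric and a compact perturbation of $(1-\Delta_\Sigma)^{-1/2}$. A field \emph{obeys} it if $u=\mathcal A(\partial_\nu u+c_0u)$ on $\Sigma$. In that case its flux through $\Sigma$ is zero.

We define a reference field $U$, a solution near $S^0$ with $\partial_\nu U=0$ on $S^0$. Near the outer rings, $U_j$ is the total field of $D^0$ for the direction $d_j$, continued analytically across the boundary. Near each inner ring, $U$ is given by the Cauchy--Kovalevskaya theorem, with $2N$ linearly independent real trigonometric polynomials as traces.

The $2N$ real components of $U$ are linearly independent on every $S_i^0$. To see this for an outer ring, note that a relation $\sum\alpha_jU_j+\beta_j\overline U_j=0$ on $S^0_i$ extends to the exterior of $D^0$ by unique continuation. The plane waves in it form an almost periodic function tending to zero, so they cancel. Then $\sum\alpha_jU_j^s$ is both outgoing and incoming, hence zero. So $\sum\alpha_je^{ikd_j\cdot X}$ solves the homogeneous Neumann problem in $O$, which gives $\alpha_j=0$. Likewise $\beta_j=0$.

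By analyticity and compactness, there is therefore an even $m\ge2$ such that
\begin{equation}\label{eq:jets}
\text{the vectors }\partial_x^\iota U(x),\ |\iota|\le m/2,\text{ span }\R^{2N}\text{ at every }x\in S^0 .
\end{equation}

\section{Analysis of the admissible fields}\label{sec:fields}

\subsection{Restoring the Neumann condition on the torus}

For $j=1,2$, let $Y_j$ be the space of functions on $\Gamma$ with finite norm $\sum_{n\in\Z^2}e^{\omega_j(n)}|\hat f(n)|$, and let $Y=Y_1$. For a finite measure $\sigma$ supported in $\{a\le|s|\le5a\}$, let $\hat\sigma(ds,n)$ be the Fourier coefficients in $(\theta,\varphi)$ of $\tilde\sigma=\Omega^2\mathfrak m^{-1}\sigma$, and put
\[
\|\sigma\|_j=\sum_n\int e^{\omega_j(n)-\tau(s,n)}|\hat\sigma(ds,n)| .
\]
We call $\sigma$ \emph{regular} if it is supported in $\{s\ge a\}$ and is a bounded function holomorphic in $\varphi$ for $|\Im\varphi|\le t_0$, or if the same holds with $\{s\le-a\}$ and $\theta$. By \eqref{eq:weights}, $\|\sigma\|_2$ is then at most a constant times the supremum of $|\sigma|$ on the strip.

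Let $G_n(s,s')$ be the Dirichlet Green function of $-\partial_s^2+\lambda(s,n)^2$ on $(-a_0,a_0)$, and let $\langle n\rangle=1+|n|$. The Liouville--Green approximation gives
\begin{equation}\label{eq:LG}
\begin{gathered}
\langle n\rangle G_n(s,s')\le C_0e^{-|\int_s^{s'}\lambda|},\qquad
|\partial_sG_n(0,s')|\le Ce^{-\tau(s',n)},\\
|\partial_sG_n(0,\pm a')|\ge C^{-1}e^{-\tau(\pm a',n)} .
\end{gathered}
\end{equation}
By the maximum principle, $C_0$ is independent of $a_0\le\pi/12$. Let $T_0\sigma$ be the function with Fourier coefficients $\int\partial_sG_n(0,s')\hat\sigma(ds',n)$.

\begin{lem}\label{lem:trace}
Let $j\in\{1,2\}$ and $(\Delta+k^2)v=-\sigma$ in $\{|s|<7a\}$. Then
\[
\|Tv\|_{Y_j}+\sum_n\langle n\rangle e^{\omega_j(n)}\big|(Tv-T_0\sigma)^\wedge(n)\big|\le C\Big(\|\sigma\|_j+\sup_{6a<|s|<7a}|v|\Big).
\]
Also, $T$ maps solutions in any neighbourhood of $\{|s|\le2a\}$ continuously into $Y_2$.
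\end{lem}

\begin{proof}
Let $w=\chi v/\mathfrak m$, where $\chi(s)$ is a cut-off which varies only in $\{6a<|s|<7a\}$. For the last assertion, let it vary just beyond $|s|=2a$ instead. By \eqref{eq:conj},
\[
w=G(\tilde\sigma+\sigma'+Vw),
\]
where $G$ acts by $G_n$ on the $n$-th mode and $\sigma'$ is smooth and supported in $\{|s|\ge2a\}$. By \eqref{eq:weights} and interior estimates, $\sigma'$ has finite norm, even with an extra factor $\langle n\rangle$, controlled by the supremum of $|v|$.

Consider the norm $\sum_n\langle n\rangle\sup_se^{\omega_j(n)-\tau(s,n)}|\hat w(s,n)|$. By \eqref{eq:LG}, $G$ is bounded from the source norm to this norm, with bound $C_0$. The exponent is Lipschitz in $n$ with constant at most $3a_0$, and $V$ is analytic. So for small $a_0$ multiplication by $V$ is bounded, uniformly in $a_0$, and $GV$ has norm $O(a_0)$. The same is true on $L^2$. We take $a_0$ so small that both norms are below $1/2$. The Neumann series then bounds $w$ in the weighted norm. Finally $Tv=\partial_sw+(\partial_s\mathfrak m/\mathfrak m)w$ at $s=0$, and \eqref{eq:LG} gives the claim.
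\end{proof}

We call $\{|s|>2a\}$ the \emph{deep region}. In the deep part of the $i$-th ring we fix a small closed ball $B_i$.

\begin{lem}\label{lem:rep}
If $P$ is large, there is a bounded linear map $\mathcal R$ from $Y$ to the measures supported in a fixed compact subset of the rings such that $T\Phi\mathcal Rf=f$.
\end{lem}

\begin{proof}
The outer rings contain the set $\{s=a',\ P\theta\in I\}$, where $I$ is a closed arc of $\R/2\pi\Z$ independent of $P$. Tur\'an's inequality \cite{Naz} states that $\sup|p|\le C_I^J\sup_I|p|$ for trigonometric polynomials $p$ of degree $J$. By the Hahn--Banach theorem there is a measure $\mu_J$ on $I$, of mass at most $CC_I^J$, whose Fourier coefficients equal $1$ at $0$ and vanish at $0<|j|\le J$.

Let $n\in\Z^2$ with $\tau_+(n)\le\tau_-(n)$. Put $J=\lfloor(1+t_0/\kappa)|n|/P\rfloor$ and
\[
\tilde\sigma_n=\frac{1}{\partial_sG_n(0,a')}\,\delta_{a'}(s)\,e^{i(n_1\theta+n_2\varphi)}\mu_J(P\theta).
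\]
We choose $P$ so that $C_I^J\le e^{\kappa|n|/4}$ for all $n$. By \eqref{eq:LG} and the choice of $a'$, the mass of $\sigma_n$ is at most $Ce^{\omega_1(n)-\kappa|n|/4}$. The mode $n$ contributes exactly $e^{i(n_1\theta+n_2\varphi)}$ to $T_0\sigma_n$, and at most $Ce^{\omega_1(n)}$ to $\|\sigma_n\|_1$. The other modes are of the form $n'=(j,n_2)$ with $|j|>t_0|n|/\kappa$. For them \eqref{eq:weights} gives $\omega_1(n')-\tau_+(n')\le-\kappa|j|$. Their total contribution to $\|\sigma_n\|_1$, and to $T_0\sigma_n$ in $Y$, is thus at most $Ce^{\omega_1(n)-\kappa|n|/4}$. If $\tau_-(n)<\tau_+(n)$ we use the inner rings in the same way.

Set $\mathcal R_0f=\sum\hat f(n)\sigma_n$. By these estimates and Lemma~\ref{lem:trace}, $T\Phi\mathcal R_0$ is the identity plus a compact operator on $Y$. Its range is closed and has finite codimension. It remains to show that the functions $T\Phi(\cdot,y)$, $y\in\bigcup B_i$, span a dense subspace, since finitely many point sources then complete $\mathcal R_0$ to a right inverse.

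Let $g\in Y^*$ annihilate them. The function $g(T\Phi(\cdot,y))$ is a solution in the deep region, so it vanishes on $\{s<-2a\}$. By (E) and a cut-off, every trigonometric polynomial is $T\Phi\sigma$ for a smooth $\sigma$ supported in $\{s<-2a\}$. Hence $g=0$.
\end{proof}

When $Tv\in Y$ we put $\mathcal Pv=v-\Phi\mathcal RTv$. Its normal derivative vanishes on $\Gamma$.

\begin{lem}\label{lem:approx}
Let $Z=(Z_1,\dots,Z_N)$ be a solution in a neighbourhood $\mathcal U$ of $S^0$. Suppose that, from the outer rings, $Z_j$ continues to a solution outside $D^0$, with $Z_j-e^{ikd_j\cdot X}$ outgoing and $\partial_\nu Z_j=0$ on $\Gamma$. Then $Z$ is a uniform limit of admissible fields on a neighbourhood of $S^0$ which depends only on $\mathcal U$, and in which these fields are solutions.
\end{lem}

\begin{proof}
We treat one component, with incident wave $u^i$. Fix $a<a_1<a''$ and a thin collar $\mathcal U'\Subset\mathcal U\cap\{|s|>a_1\}$ of $S^0$, invariant under the shifts of $x_2$ and disjoint from the sources of $\mathcal R$.

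Cutting $Z$ off inside the outer rings gives the solution of the Neumann problem outside $O$ with a smooth source $\sigma_+$, supported in these rings away from $\mathcal U'$. On the inner part of $\mathcal U'$, a cut-off gives $Z=u^i+\Phi\sigma_++\Phi\sigma_-+Z'$. Here $\sigma_-$ is smooth and supported in the inner rings away from $\mathcal U'$, and $Z'$ is a solution near the closure $F$ of the inner rings with their collars. At the cost of a small error we may assume that $\sigma_+$ is a trigonometric polynomial in $\varphi$, and that $\sigma_-$ and $Z'$ are trigonometric polynomials in $\theta$. Then $v_0=u^i+\Phi\sigma_++\Phi\sigma_-$ has $Tv_0\in Y$.

It suffices to find $v_1$, with sources inside $K$, such that $\|T(v_0+v_1)\|_Y$ and $\sup_F|v_1-Z'|$ are small. Indeed, $\mathcal P(v_0+v_1)$ is then close to $Z$ near the inner rings. It is also close to $Z$ near the outer rings, by well-posedness of the Neumann problem outside $O$.

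Choose a trigonometric polynomial $f$ close to $-Tv_0$ in $Y$, and let $v$ be given by (E). Since $\theta$ is a Euclidean rotation angle, $v$ has finitely many modes in $\theta$. The closed set $\{s\ge-a_1\}\cup F$ has a bounded connected complement. By Runge approximation (the Hahn--Banach theorem and unique continuation), a combination $v_1$ of point sources inside $K$ approximates $v$ locally uniformly on $\{s\ge-a_1\}$, and $Z'$ uniformly on $F$. Project $v_1$ onto the finitely many $\theta$-modes that occur in $v$ and $Z'$. Cutting off $v_1-v$ in $\{-a_1<s<-a\}$ now produces a small regular source, so $T(v_1-v)$ is small in $Y$ by Lemma~\ref{lem:trace}. The projected field has its sources in $\{s<-a_0\}$. A second Runge approximation, on $\{s\ge-a_0\}$, moves them back inside $K$.
\end{proof}

\subsection{Adjusting the fluxes}

By a \emph{space of corrections} $\mathcal W$ we mean the Banach space of fields $\mathcal Pv$, where $v$ is the sum of an outgoing solution outside $K$ and of a combination of point sources at finitely many fixed points of $\bigcup B_i$. It is normed by the $H^{1/2}(\Sigma)$ norm of the first term and the coefficients of the second. For a field $u$ we define on $\mathcal W$ the linear map
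\[
\mathfrak L_uw=\Big(\int_{S_i}u^\alpha\partial_\nu w-w\,\partial_\nu u^\alpha\Big)_{i,\alpha}.
\]

\begin{lem}\label{lem:flux}
\begin{enumerate}[i)]
\item There are $\mathcal W$ and $C$ with the following property. If $u$ is admissible, $\|\mathfrak L_u-\mathfrak L_U\|\le1/C$ and $e=\sum_i|\mathfrak F_i(u)|\le1/C$, then all the fluxes of $u+w$ vanish for some $w\in\mathcal W^N$ with $\|w\|\le Ce$.
\item Let $u^*$ be admissible, with $\partial_\nu u^*=0$ on a surface $S^*$ which is $C^1$-close to $S^0$, and with real components linearly independent on every $S_i^*$. Let $(c_0,\mathcal A^*)$ be a law. Then there are $\mathcal W$ and $C$ such that i) holds with $u^*$ in place of $U$, and with the following addition. For any law $(c_0,\mathcal A)$ with $\|\mathcal A-\mathcal A^*\|\le1/C$, if $\|u-\mathcal A(\partial_\nu u+c_0u)\|_{H^{1/2}(\Sigma)}$ is added to $e$, then $u+w$ can also be made to obey this law.
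\end{enumerate}
\end{lem}

\begin{proof}
In case ii) we omit one inner ring $i_0$. Its flux vanishes once the other conditions hold, by Green's formula inside $\Gamma$. The equations for $w$ are quadratic. By Graves' surjection theorem \cite{Gra}, it is enough to show that the following linear map is onto: $\mathfrak L_U$ in case i), and
\[
w\mapsto\big((\mathfrak L_{u^*}w)_{i\ne i_0},\ w-\mathcal A^*(\partial_\nu w+c_0w)\big)
\]
in case ii). On the first summand of $\mathcal W$, the last component is twice the identity plus a compact operator. So the range is closed and has finite codimension. It therefore suffices to show that its annihilator is trivial when all points of $\bigcup B_i$ are allowed.

An element of the annihilator gives a functional
\[
\ell(w)=\sum_i\int_{S_i}(V_i\,\partial_\nu w-w\,\partial_\nu V_i)+\int_\Sigma(z\,\partial_\nu w-z'w),
\]
where $V_i$ is a complex combination of the real components of $U$, or of $u^*$. In case i), $z=z'=0$. In case ii), $V_{i_0}=0$ and $(z,z')=-(\mathcal A^*\zeta,\zeta-c_0\mathcal A^*\zeta)$ with $\zeta\in H^{-1/2}(\Sigma)$.

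For $y$ in the deep region, off the surfaces, put $p(y)=\ell(\mathcal P\Phi(\cdot,y))$. This is a sum of layer potentials and of an outgoing solution in the whole deep region. It vanishes inside $K$ and on each $B_i$, hence in the deep part of each ring. By the jump relations, its exterior Cauchy data are, up to sign, those of $V_i$ on the deep part of $S_i$, and $(z,z')$ on $\Sigma$.

The deep region outside the rings and $K$ has one component on each side of $\Gamma$. On the outer one, unique continuation gives $p=\pm V_i$ for each outer ring. So $V_i$ is outgoing and satisfies the Neumann condition on $\Gamma$ and on all outer rings, whence $V_i=0$. On the inner one $p=0$: in case i) because $p$ has no jump across $\Sigma$, and in case ii) because $V_{i_0}=0$. Thus all $V_i$ vanish and $\zeta=0$. Linear independence finishes the proof.
\end{proof}

\subsection{Oscillating corrections}

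Let $\eta>0$ be small and let $q$ be a large integer. We say that $S$ has \emph{level} $L$, where $L$ is a large multiple of $q$, if $H$ is a trigonometric polynomial of degree at most $L$ on each ring and $\|H\|_{C^{m+5}}\le\eta$. We write $f=O_L(\epsilon)$ if
\[
\|f\|_{C^j}\le C_j\,\epsilon L^j\quad\text{for every }j,
\]
with constants independent of $L$. By Bernstein's inequality, the derivatives of $H$ up to order five are $O_L(1)$. We put $\Lambda=L^b$, with an integer $b\ge10$ to be fixed later, and
\[
\mathcal C=\{\gamma\in\Z^2:\ |\gamma_2|<\eta|\gamma_1|\}.
\]
Let $E(S,\varrho)$ be the set of points which are outside $S$ or within distance $\varrho$ of $S$.

\begin{prop}\label{prop:beam}
The following holds if $q$ is large and then $\eta$ is small. Let $S$ have level $L$, let $\gamma\in\mathcal C$, $J\in\mathbb N$, and let $\alpha=O_L(1)$ be a function on $S$. There is a correction $w$, which is a solution in $E(S,2/\Lambda)$, such that
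\[
|w|\le C\Lambda\ \text{ in }E(S,2/\Lambda),\qquad
|\partial_\nu w-\alpha e^{i\Lambda\gamma\cdot x}|\le C\Lambda^{-J}\ \text{ on }S .
\]
Moreover $|w|\le Ce^{-\Lambda/C}$ outside $S$ at any fixed positive distance from it.
\end{prop}

\begin{proof}
By linearity we may take $\alpha$ supported on one ring. Let $g_t$ be the shift of $x_2$ for that ring, and let $l=\Lambda|\gamma_1|/q$, which is an integer.

\emph{Step 1: concentrated solutions.} For $y\in S_i$ put
\[
\rho=\frac{|\gamma_1|}{q|\nabla_S(\gamma\cdot x)|},\qquad
e=\frac{\nabla_S(\gamma\cdot x)}{|\nabla_S(\gamma\cdot x)|},\qquad
\cc(y)=y-\rho\nu,\qquad\zeta(y)=\rho(\nu+ie).
\]
Let $\beta(X;\cc,\zeta)=\zeta\cdot(X-\cc)/(X-\cc)^2$. Then $|\beta|\le\rho/|X-\cc|$, and at $X=y$ we have $\beta=1$ and $\nabla\beta=(ie-\nu)/\rho$. Since $\zeta\cdot\zeta=0$, the function $\beta^lA_l(|X-\cc|)$ is an outgoing solution for $X\ne\cc$, where $A_l(R)$ is a multiple of $R^lh_l^{(1)}(kR)$. With a suitable normalization,
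\[
RA_l(R)=e^{ikR}\sum_{j\le l}\frac{2^j\,l!\,(2l-j)!}{(2l)!\,(l-j)!}\,\frac{(-ikR)^j}{j!}.
\]
This function is entire, is bounded by $e^{2k|R|}$, and tends to $1$ locally uniformly as $l\to\infty$.

We now move these solutions along the ring. Let $\cc^0,\zeta^0$ be the above quantities in the \emph{model case} $S=S^0$, $\gamma_2=0$, and let $p\in S^0$ have the same coordinates as $y$. Put
\[
\cc_t=\cc^0(g_tp)+\cc(y)-\cc^0(p),\qquad\zeta_t=M(y)\zeta^0(g_tp),
\]
where $M(y)$ is the positive multiple of a rotation which takes $\zeta^0(p)$ to $\zeta(y)$. Define
\[
\Psi(X,y,t)=\beta(X;\cc_t,\zeta_t)\exp\big(\cos t-1+\varpi(y)\sin t\big),
\]
with $\varpi(y)$ chosen so that $\partial_t\Psi(y,y,0)=0$. In the model case $\varpi=0$, since $e$ and $\nu$ are orthogonal to the orbits of $g_t$. Because $le/\rho=\Lambda\nabla_S(\gamma\cdot x)$, for each $X\in S_i$ the function $e^{i\Lambda\gamma\cdot x(y)}\Psi^l$ has a critical point at $(y,t)=(X,0)$.

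For large $q$, the ball of radius $2\rho$ internally tangent to $S^0_i$ at any point lies in the ring. So in the model case $|\Psi|\le\exp(-C^{-1}(|X-y|^2+t^2))$ for bounded $X$ outside the ring and $|t|\le\pi$. Now take $\eta$ small in terms of $q$. Then $\Psi$ is $C^2$-close to the model, and $\log|\Psi|$ still vanishes at $X=y$, $t=0$, together with its derivatives along $S$ and in $t$. Hence the Gaussian bound persists for $X\in S_i$. Also $|\Psi|$ decreases along $\nu$ near $\{X=y,\ t=0\}$, and $|\Psi|\le1-1/C$ elsewhere in $E(S,2/\Lambda)$. In particular $|\Psi|^l\le C$ in $E(S,2/\Lambda)$.

\emph{Step 2: superposition.} For $\alpha'=O_L(1)$ let
\[
v(X)=l^{1/2}\int_{S_i}\int_{-\pi}^{\pi}\alpha'(y)\,e^{i\Lambda\gamma\cdot x(y)}\,\Psi(X,y,t)^lA_l(|X-\cc_t|)\,dt\,dS(y).
\]
By Step 1, $|v|\le C\Lambda$ in $E(S,2/\Lambda)$, and $v$ is exponentially small there away from $S_i$.

To evaluate $\partial_\nu v$ on $S_i$ we use stationary phase for phases with nonnegative imaginary part \cite[Theorem 7.7.5]{Hor}. At a nondegenerate critical point it gives a full expansion whose terms are differential operators applied to the amplitude. The remainders are uniform when the amplitude and the phase are bounded in $C^\infty$ and the gradient of the phase is bounded below by a multiple of the distance to the critical point. We dilate $(y,t)$ by the factor $L$ about $(X,0)$. The large parameter becomes $l/L^2$, these hypotheses hold uniformly on the unit ball, and the rest of the integral is exponentially small. Thus, for $J'$ large,
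\[
\partial_\nu v=e^{i\Lambda\gamma\cdot x}\Big(p_0\alpha'+\sum_{1\le j\le J'}(L^2/\Lambda)^j\mathcal L_j\alpha'\Big)+O(\Lambda^{-J}).
\]
Here the differential operators $\mathcal L_j$ preserve the class $O_L(1)$, and $p_0^{\pm1}=O_L(1)$ because $\partial_\nu\beta=-1/\rho$. Finitely many successive approximations give $\alpha'=O_L(1)$ for which the bracket is $\alpha+O(\Lambda^{-J})$.

\emph{Step 3: the trace on $\Gamma$.} We claim that $\|Tv\|_Y\le C2^{-l}$. Then $w=\mathcal Pv$ has all the required properties. In this step $C_1$ denotes constants independent of $q$.

Let $\chi$ be a $g_t$-invariant cut-off which equals $1$ outside the ring and near its boundary, and which vanishes near all the centres $\cc_t$. We let it vary in a layer at distance at least $1/(C_1q)$ from $S_i^0$ and from these centres. Then $\chi v=\Phi\sigma$ with $\sigma=-[\Delta,\chi]v$. We show that $\sigma$ is regular.

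In the integral for $v(g_zX)$ replace $t$ by $t+z$. The vector field $\nu/|\nabla_Sx_1|$ on $S_i^0$ is invariant under the conformal maps $g_z$. Therefore, for small $\eta$,
\[
g_{-z}\cc_{t+z}=\cc_t+O(q^{-2}),\qquad|\Im z|\le t_0 .
\]
By \eqref{eq:mob}, for $X$ in the layer, $(g_zX-\cc_{t+z})^2$ has positive real part comparable to $|X-\cc_t|^2$. Since $|\zeta_{t+z}|\le C_1/q$, we get $|\Psi(g_zX,y,t+z)|\le C_1$. So $\sigma$ is regular, and Lemma~\ref{lem:trace} gives $\|Tv\|_{Y_2}\le Cl^2C_1^l$.

On the other hand $|\Psi|\le C_1/q$ near $\Gamma$, so $\sup|Tv|\le Cl^2(C_1/q)^l$. Choose $\vartheta>0$ with $\omega_1+\kappa|n|/2\le(1-\vartheta)\omega_2$. Interpolating the two bounds for each Fourier coefficient gives $\|Tv\|_Y\le Cl^2(C_1q^{-\vartheta})^l$. This proves the claim for large $q$.
\end{proof}

We now fix $q$ and $\eta$. We also take $\eta$ so small that the sources of $\mathcal R$ and the balls $B_i$ stay inside $S$, and that \eqref{eq:jets} and the first hypothesis of Lemma~\ref{lem:flux} i) hold uniformly for fields which are $\eta$-close to $U$ in $C^m$ near $S$.

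\section{Corrugation of the rings}\label{sec:corr}

Let $S$ have level $L$. We use normal coordinates $(x,t)$, with $t>0$ outside $S$. Let $\mathsf g_t$ be the metric of the parallel surface and $\mathsf j_t$ its area element relative to $S$. In this section $\dv$, $\nabla$ and $|\gamma|$ refer to the metric of $S$.

Let $v$ be a solution, and let $\mathcal N(h,v)\,dS$ be its normal derivative on the surface $\{t=h(x)\}$ multiplied by the area element of that surface. Integrating the Helmholtz equation from $t=0$ to $t=h$ gives
\begin{equation}\label{eq:N}
\mathcal N(h,v)=\partial_\nu v|_S-\dv\int_0^h\mathsf j_t\,\mathsf g_t^{-1}d_xv\,dt-k^2\int_0^h\mathsf j_t\,v\,dt .
\end{equation}
As in the expansions used for water waves \cite{CrS}, we write its Taylor series in $h$ as $\partial_\nu v-\sum_{j\ge1}\mathcal T_j(h)v$, where
\[
\mathcal T_j(h)v=\frac1{j!}\Big[\dv\big(h^j\partial_t^{j-1}(\mathsf j_t\mathsf g_t^{-1}d_xv)\big)+k^2h^j\partial_t^{j-1}(\mathsf j_tv)\Big]_{t=0}.
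\]
In particular
\[
\mathcal T_1(h)v=\mathsf B_hv:=\dv(h\nabla v)+k^2hv,\qquad
\mathcal T_2(h)v=\mathsf C_{h^2}v+\tfrac12\mathsf B_{h^2}\partial_\nu v,
\]
where $\mathsf C_f$ is a real symmetric second order operator on $S$, linear in $f$.

\subsection{The effective operators}

For $\gamma\in\mathcal C$ and $\alpha=O_L(1)$, the \emph{boundary layer} with Neumann data $\alpha e^{i\Lambda\gamma\cdot x}$ is
\[
\mathcal E[\alpha e^{i\Lambda\gamma\cdot x}]=\Lambda^{-1}e^{i\Lambda\gamma\cdot x-\Lambda t|\gamma|}\sum_{n=0}^{J'}\Lambda^{-n}p_n(x,\Lambda t),\qquad p_0=-\alpha/|\gamma| .
\]
The $p_n$ are polynomials in $\Lambda t$. They are determined recursively by the Neumann data and by the Helmholtz equation, whose coefficients are expanded in $t$. Their coefficients are differential operators of order at most $n$ applied to $\alpha$, and are $O_L(L^n)$. The order $J'$ is taken as large as needed. We extend $\mathcal E$ linearly to finite sums of such data. The \emph{mean} of a finite sum $\sum\alpha_\gamma e^{i\Lambda\gamma\cdot x}$ is its coefficient $\alpha_0$.

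\begin{lem}\label{lem:layer}
Let $j,J''\in\mathbb N$. If $J$ and $J'$ are large, the correction $w$ of Proposition~\ref{prop:beam} and the layer $\mathcal E[\alpha e^{i\Lambda\gamma\cdot x}]$ agree on $S$ up to $O(\Lambda^{-J''})$, together with all their derivatives of order at most $j$.
\end{lem}

\begin{proof}
Take a collar $0<t<t_1$ of small fixed width, so that the Helmholtz form is coercive on functions vanishing at $t=t_1$. The difference of the two functions satisfies the equation in the collar, the homogeneous Neumann condition at $t=0$ and the homogeneous Dirichlet condition at $t=t_1$, up to arbitrarily high powers of $1/\Lambda$. Its $L^2$ norm is then equally small. Its $C^i$ norms are $O(\Lambda^{i+1})$, by interior estimates for $w$. Interpolation concludes the proof.
\end{proof}

For $h=\alpha\cos(\Lambda\gamma\cdot x)$ with $\alpha$ real, let $Q_\gamma(\alpha,\alpha)f$ be the mean of $\mathsf B_h\mathcal E[\mathsf B_hf]+\mathsf C_{h^2}f$. We define $Q_\gamma(\alpha,\beta)$ by polarization.

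\begin{lem}\label{lem:Q}
There is an expansion $Q_\gamma(\alpha,\beta)\sim\sum_{n\ge0}\Lambda^{1-n}Q_{\gamma,n}(\alpha,\beta)$, in which $Q_{\gamma,n}(\alpha,\beta)$ is a real symmetric differential operator of order at most $n+2$. Its coefficients are smooth functions of finitely many derivatives of $H,\alpha,\beta$. If $\alpha,\beta,f=O_L(1)$, then $Q_{\gamma,n}(\alpha,\beta)f=O_L(L^{2n+4})$. Moreover $Q_{j\gamma,n}=j^{1-n}Q_{\gamma,n}$ for $j\in\mathbb N$, and
\begin{equation}\label{eq:Q0}
Q_{\gamma,0}(\alpha,\beta)f=\tfrac12\dv\big(\alpha\beta|\gamma|^{-1}(\gamma\cdot\nabla f)\,\gamma^\sharp\big).
\end{equation}
If $n$ is even and $\gamma$ runs over $n+3$ pairwise nonparallel covectors, the principal symbols of $Q_{\gamma,n}(1,1)$ span the homogeneous polynomials of degree $n+2$ at each point.
\end{lem}

\begin{proof}
Each factor $\mathsf B_h$ contributes terms $\Lambda^i$ times an operator of order at most $2-i$. The trace of the layer contributes terms $\Lambda^{-1-i}$ times an operator of order at most $i$. This gives the expansion, the orders, the bounds and the homogeneity. For fixed $f,f'$ and $\Lambda\to\infty$, oscillating terms integrate to $O(\Lambda^{-\infty})$, so that
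\[
\int_Sf'\,Q_\gamma(\alpha,\alpha)f\sim\int_S(\mathsf B_hf')\,\mathcal E[\mathsf B_hf]+\int_Sf'\,\mathsf C_{h^2}f .
\]
The right-hand side is symmetric in $f,f'$ up to the order of truncation, by Green's formula for two layers. Since $\mathsf B_hf=-\Lambda\alpha\sin(\Lambda\gamma\cdot x)\,\gamma\cdot\nabla f+O(1)$, the same formula shows that the leading term is $\Lambda$ times \eqref{eq:Q0}.

In the terms of order $n+2$ all derivatives fall on $f$. They can thus be computed with frozen coefficients and $k=0$. For even $n$, the principal symbol is $-\alpha\beta/2$ times the Taylor term of degree $n+2$ in $\xi$ of
\[
\frac{(\xi\cdot(\gamma+\xi))^2}{|\gamma+\xi|}.
\]
Identify the cotangent plane with $\mathbb C$ and normalize $\gamma=1$, $\xi=z$. This function becomes
\[
\tfrac14\big[z^2(1+z)^{-1/2}(1+\bar z)^{3/2}+2z\bar z(1+z)^{1/2}(1+\bar z)^{1/2}+\bar z^2(1+z)^{3/2}(1+\bar z)^{-1/2}\big].
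\]
The coefficient of $z^i\bar z^j$ is
\[
\frac19\binom{3/2}{i}\binom{3/2}{j}\big[3i(i-1)+2ij+3j(j-1)\big],
\]
which is nonzero whenever $i+j\ge2$. Rotating $\gamma$ by an angle $\phi$ multiplies it by the $(j-i)$-th power of $\cos\phi+\sqrt{-1}\sin\phi$. The last assertion follows from a Vandermonde determinant.
\end{proof}

We now choose the frequencies. Put
\[
A=2m+3,\qquad r_0=24b .
\]
Take $m+1$ pairwise nonparallel $e\in\mathcal C$, and $m+1$ distinct positive multiples of each. Let $\mathcal G$ be the set of all these multiples. Choosing them successively, each much longer than the previous ones, we arrange that
\begin{equation}\label{eq:nonres}
\sum_{\gamma\in\mathcal G}j_\gamma\gamma\in\mathcal C\quad\text{whenever }j_\gamma\in\Z,\ 0<\sum|j_\gamma|\le r_0 .
\end{equation}
In particular these sums are nonzero. The next lemma fixes $b$. There is no circularity, because the power of $L$ lost in its proof depends only on $m$.

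\begin{lem}\label{lem:solve}
Let $b$ be large in terms of $m$. Let $u=O_L(1)$ be an $\R^{2N}$-valued function on $S$ which satisfies \eqref{eq:jets} uniformly. Let $E=O_L(\epsilon)$ satisfy $\int_{S_i}u\wedge E=0$ for all $i$. Then there are real functions $\beta_0=O_L(\epsilon\Lambda)$ and $\beta_\gamma=O_L(\epsilon\Lambda^m)$ such that
\[
\mathsf B_{\beta_0}u+\sum_{\gamma\in\mathcal G}Q_\gamma(1,\beta_\gamma)u=E+O_L(\epsilon\Lambda^{-1/2}).
\]
\end{lem}

\begin{proof}
By \eqref{eq:jets} there are real differential operators $\mathsf D_\alpha$ of order at most $m/2$, with coefficients $O_L(1)$, such that $\mathsf D_\alpha u^{\alpha'}=\delta_{\alpha\alpha'}$. Split the matrix $E^\alpha u^{\alpha'}$ into its symmetric part $\mathsf S_{\alpha\alpha'}$ and its antisymmetric part. The latter has zero integral on each $S_i$. So it equals $\dv\mathsf Y_{\alpha\alpha'}$ for vector fields $\mathsf Y_{\alpha\alpha'}=-\mathsf Y_{\alpha'\alpha}=O_L(\epsilon)$. The scalar operator
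\[
\mathsf P=\sum_\alpha\big(E^\alpha\mathsf D_\alpha+\mathsf D_\alpha^*E^\alpha\big)
-\sum_{\alpha,\alpha'}\mathsf D_\alpha^*\big(\mathsf S_{\alpha\alpha'}+2\mathsf Y_{\alpha\alpha'}\cdot\nabla+\dv\mathsf Y_{\alpha\alpha'}\big)\mathsf D_{\alpha'}
\]
is real and symmetric, and $\mathsf Pu=E$. A real symmetric operator has even order, so $\mathsf P$ has order at most $m$.

Using the last assertion of Lemma~\ref{lem:Q}, we remove the principal symbols of orders $m,m-2,\dots,4$ in turn. What remains has the form $\dv(\mathsf a\nabla)+\mathsf c$, and is a sum of $\mathsf B_{\mathsf c/k^2}$ and of operators \eqref{eq:Q0}. Thus
\[
\mathsf P=\mathsf B_{\beta_0}+\sum_e\sum_{n=0}^mQ_{e,n}(1,b_{e,n}),\qquad\beta_0,\ b_{e,n}=O_L(\epsilon L^{C(m)}).
\]
For each $e$, solve the Vandermonde system $\sum_j(j\Lambda)^{1-n}\beta_{je}=b_{e,n}$, $0\le n\le m$, where $je$ runs over the chosen multiples of $e$. Then $\beta_\gamma=O_L(\epsilon\Lambda^{m-1}L^{C(m)})$. The terms with $n\le m$ reproduce $\mathsf Pu=E$, and the others are $O_L(\epsilon\Lambda^{-1}L^{C(m)})$. It suffices to take $b\ge2C(m)$.
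\end{proof}

\subsection{The inductive step}

The operator \eqref{eq:Q0} has a sign when $\alpha=\beta$. As in Nash's scheme, we therefore leave at each stage a prescribed defect, which the next corrugation removes. Let
\[
\Pi_{S,\Lambda}=\sum_{\gamma\in\mathcal G}\sum_{n\le2A}\Lambda^{1-n}Q_{\gamma,n}(1,1).
\]

\begin{defin}\label{def:appr}
Let $\mu\in\mathbb N$, $\Lambda=L^b$ and $\delta=\Lambda^{-\mu}$. A pair $(S,u)$ is an \emph{$(L,\mu)$-approximation} if
\begin{enumerate}[a)]
\item $S$ has level $L$;
\item $u$ is admissible, and within distance $1/L$ of $S$ it is a solution with $\|u-U\|_{C^m}\le\eta$;
\item all the fluxes of $u$ vanish;
\item $|\partial_\nu u-\delta^2\Pi_{S,\Lambda}u|\le\delta^2\Lambda^{-A-1}$ on $S$.
\end{enumerate}
\end{defin}

\begin{prop}\label{prop:step}
There is $\mu_0$ with the following property. Let $\mu\ge\mu_0$, $\mu'\in\{\mu,\mu+1\}$ and $L\ge L_0(\mu)$. Put $L'=\Lambda^2$, $\Lambda'=L'^{\,b}$ and $\delta'=\Lambda'^{-\mu'}$. For every $(L,\mu)$-approximation $(S,u)$ there are a surface $S'$, whose height $H'$ has degree at most $L'$, and a vector $w$ of corrections such that
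\begin{gather}
\|H'-H\|_{C^j}+\|w\|_{C^j(E(S,1/\Lambda))}\le C_j\,\delta\Lambda^{j+3}\quad\text{for all }j,\label{eq:inc}\\
|\mathfrak F_i(u+w)|\le\delta'^3,\qquad
\big|(\partial_\nu-\delta'^2\Pi_{S',\Lambda'})(u+w)\big|\le\delta'^2\Lambda'^{-A-2}\ \text{ on }S'.\label{eq:res}
\end{gather}
Moreover $|w|\le Ce^{-\Lambda/C}$ outside $S$ at any fixed positive distance from it. The constants may depend on $\mu$, but not on $L$, $S$ or $u$.
\end{prop}

\begin{proof}
By b) and interior estimates, $\partial_t^ju=O_L(L^j)$ on $S$. Interpolating d) with the resulting bounds for derivatives of high order, we get
\begin{equation}\label{eq:start}
\partial_\nu u-\delta^2\Pi_{S,\Lambda}u=O_L(\delta^2\Lambda^{-A}).
\end{equation}

\emph{Step 1: removing the oscillating terms.} For real amplitudes $\boldsymbol\alpha=(\alpha_0,(\alpha_\gamma))=O_L(\delta)$ let
\[
h=\alpha_0+\sum_{\gamma\in\mathcal G}\alpha_\gamma\cos(\Lambda\gamma\cdot x).
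\]
Put $w_0=u$. For $1\le j\le r_0$, define successively
\[
f_j=\sum_{i=1}^j\mathcal T_i(h)w_{j-i},\qquad M_j=\text{the mean of }f_j,\qquad w_j=\mathcal E[f_j-M_j].
\]
By \eqref{eq:nonres}, all the nonzero frequencies in $f_j$ belong to $\Lambda\mathcal C$. The amplitudes of $f_j$ are $j$-linear in $\boldsymbol\alpha$. By induction they are $O_L(\Lambda(\delta\Lambda)^j)$.

Let $w=w(\boldsymbol\alpha)$ be obtained from $w_1+\dots+w_{r_0}$ by replacing each layer, in each complex component, by the correction of Proposition~\ref{prop:beam}. It satisfies \eqref{eq:inc} and is exponentially small away from $S$. For $\mu\ge2$ we have $\Lambda(\delta\Lambda)^{r_0+1}\le\Lambda^{-12b\mu}\le\delta'^3$. So Taylor's formula in \eqref{eq:N} and Lemma~\ref{lem:layer} give
\begin{equation}\label{eq:mean}
\mathcal N(h,u+w)=\partial_\nu u-\sum_{j=1}^{r_0}M_j(\boldsymbol\alpha)+O(\delta'^3).
\end{equation}
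We also have $|\mathfrak F_i(u+w)|\le\delta'^3$. Indeed, $\mathfrak F_i(u)=0$. The flux of $w$ can be computed away from $S$, where $w$ is exponentially small. Up to the errors of Lemma~\ref{lem:layer}, the cross terms are integrals over $S_i$ of slow amplitudes against $e^{i\Lambda\gamma\cdot x}$ with $\gamma\ne0$, and these are $O(\Lambda^{-\infty})$.

\emph{Step 2: prescribing the mean.} Put
\[
F=\delta'^2\Pi_{S,\Lambda'}u=O_L(\delta'^2\Lambda'^2),\qquad
E(\boldsymbol\alpha)=\partial_\nu u-F-\sum_jM_j(\boldsymbol\alpha),\qquad\epsilon_*=\delta^{1/2}\delta'^2 .
\]
We shall achieve $E=O_L(\epsilon_*)$. By the definition of $Q_\gamma$,
\[
\sum_jM_j=\mathsf B_{\alpha_0}u+\sum_\gamma Q_\gamma(\alpha_\gamma,\alpha_\gamma)u+M'(\boldsymbol\alpha),
\]
where $M'$ consists of $\mathsf C_{\alpha_0^2}u$, of the mean of $\frac12\mathsf B_{h^2}\partial_\nu u$, and of the $M_j$ with $j\ge3$. We keep
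\begin{equation}\label{eq:range}
\alpha_0=O_L(\delta^2),\qquad\alpha_\gamma-\delta=O_L(\delta\Lambda^{m-A}).
\end{equation}
Note that $\partial_\nu u=O_L(\delta^2\Lambda^2)$. In the range \eqref{eq:range} we thus have $M'=O_L(\delta^3\Lambda^5)$, and by multilinearity an increment $O_L(\varrho)$ of $\boldsymbol\alpha$ changes $M'$ by $O_L(\varrho\delta^2\Lambda^5)$.

We start from $\alpha_0=0$, $\alpha_\gamma=\delta$. By \eqref{eq:start} and Lemma~\ref{lem:Q}, $E=O_L(\delta^2\Lambda^{-A})$ if $\mu_0$ is large. Suppose now that $E=O_L(\epsilon)$ with $\epsilon_*\le\epsilon\le\delta^2\Lambda^{-A}$. Compute the flux of $u+w$ on $\{t=h\}$. There $u+w=u|_S+O(\delta\Lambda^3)$, and $\int_{S_i}u\wedge F=0$ because $\Pi_{S,\Lambda'}$ is symmetric. So \eqref{eq:mean} gives
\[
\Big|\int_{S_i}u\wedge E\Big|\le C\delta\Lambda^3(\epsilon+\delta'^2\Lambda'^2)+C\delta'^3\le C\epsilon/\Lambda
\]
for large $\mu_0$. The Gram matrix of $u$ on $S_i$ is uniformly invertible. Hence there are constant matrices $Z_i=O(\epsilon/\Lambda)$ with $\int_{S_i}u\wedge(E-Z_iu)=0$.

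Apply Lemma~\ref{lem:solve} to $E-Z_iu$. Add $\beta_0$ to $\alpha_0$, and $\beta_\gamma/(2\delta)$ to $\alpha_\gamma$. The new $E$ is the sum of four terms:
\begin{itemize}
\item $Z_iu=O_L(\epsilon/\Lambda)$;
\item the error $O_L(\epsilon\Lambda^{-1/2})$ of Lemma~\ref{lem:solve};
\item the products in $Q_\gamma$ of the increment with $\alpha_\gamma-\delta$ and with itself, which are $O_L(\epsilon\Lambda^{2m+2-A})=O_L(\epsilon/\Lambda)$;
\item the change of $M'$, which is $O_L(\epsilon\delta\Lambda^{m+5})$.
\end{itemize}
So $\epsilon$ is replaced by $\epsilon\Lambda^{-1/2}$, and \eqref{eq:range} is preserved. After a number of such steps which depends only on $b$ and $\mu$, we reach $E=O_L(\epsilon_*)$.

\emph{Step 3: the new surface.} By \eqref{eq:mean}, the normal derivative of $u+w$ on $\{t=h\}$ is now $F+O(\epsilon_*)$. This surface is a graph over $S^0$, and its height differs from $H$ by $O(\delta\Lambda^j)$ in every $C^j$. Truncate the Fourier series of this difference at degree $\Lambda^2$ to define $H'$. The truncation changes it by $O(\Lambda^{-\infty})$ in every $C^j$. This proves \eqref{eq:inc}.

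Finally, replacing $(S,u)$ by $(S',u+w)$ in the definition of $F$ changes $F$ by at most $\delta'^2\Lambda'\delta\Lambda^{C(A)}$, by \eqref{eq:inc} and Lemma~\ref{lem:Q}. For large $\mu_0$ this is at most $\epsilon_*$, and $C\epsilon_*\le\delta'^2\Lambda'^{-A-2}$. This proves \eqref{eq:res}.
\end{proof}

\section{The resonant core and the proof of the main theorem}\label{sec:core}

\subsection{Realizing a law by a sound-hard core}

Let $c_0\in\R$, and let $M$ be a Lipschitz obstacle inside $K$. We set $\mathcal A_Mg=v|_\Sigma$, where $v$ is the solution in $K\backslash\overline M$ with
\[
\partial_\nu v=0\ \text{ on }\partial M,\qquad\partial_\nu v+c_0v=g\ \text{ on }\Sigma,
\]
provided that this problem is uniquely solvable. Then $(c_0,\mathcal A_M)$ is a law. A field which obeys it extends into $K\backslash\overline M$ as a solution satisfying the Neumann condition on $\partial M$.

Fix an open cube $M_0\Subset K$. The problem for $M_0$ is uniquely solvable when $c_0$ is not real. By the analytic Fredholm theorem, $\mathcal A_{M_0}$ therefore exists for all real $c_0$ outside a discrete set.

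\begin{prop}\label{prop:core}
Suppose that $\mathcal A_{M_0}$ exists, and let $\mathcal K:H^{-1/2}(\Sigma)\to H^{1/2}(\Sigma)$ be real, symmetric and of finite rank. Then $\mathcal A_{M_0}+\mathcal K$ is a limit in operator norm of operators $\mathcal A_M$, where $M\Subset K$ is a smooth obstacle.
\end{prop}

\begin{proof}
Let $\mathfrak a(v)=\int_{K\backslash M_0}(|\nabla v|^2-k^2v^2)+c_0\int_\Sigma v^2$. Let $\Xi$ be the top face of the cube, and $(\cdot,\cdot)$ the scalar product of $L^2(\Xi)$. We work with real functions.

\emph{Step 1: a nonlocal condition on $\Xi$.} For $f\in C_c(\Xi)$, let $\mathsf Gf$ be the solution associated with $\mathfrak a$ and the source $f$. The traces $\mathsf Gf|_\Sigma$ are dense in $H^{1/2}(\Sigma)$, by duality and unique continuation from $\Xi$. So we may assume that $\mathcal K=\sum\mathsf k_{pp'}\,\mathsf Gf_p\otimes\mathsf Gf_{p'}$. With $\mathsf h_{pp'}=(f_p,\mathsf Gf_{p'})$, we may also assume that $\mathsf k$ and $\mathsf k^{-1}+\mathsf h$ are invertible. Let $\mathsf t=-(\mathsf k^{-1}+\mathsf h)^{-1}$. By the resolvent formula, the form $\mathfrak a(v)+\sum\mathsf t_{pp'}(f_p,v)(f_{p'},v)$ is invertible, and its operator on $\Sigma$ is $\mathcal A_{M_0}+\mathcal K$.

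Splitting the $f_p$ into positive and negative parts and polarizing, we rewrite this form as
\begin{equation}\label{eq:form}
\mathfrak a(v)+\sum_pt_p\,(f_p,v)^2,\qquad t_p\in\R\backslash\{0\},
\end{equation}
with finitely many new functions $f_p\ge0$. We approximate these weakly in $L^2$ by bounded nonnegative functions supported on finitely many small closed squares, all the squares being pairwise disjoint. Since the trace map into $L^2(\Xi)$ is compact, the form changes little in norm. We can then choose smooth Jordan domains $\Xi_p\Subset\Xi$, with disjoint closures, such that $\Xi_p$ contains the support of $f_p$. After a slight dilation, $k^2$ is not a Neumann eigenvalue of any $\Xi_p$.

\emph{Step 2: resonant cavities.} Fix a small depth $\ell$ with $k\ell<\pi$. Cut the cylinder $\Xi_p\times(0,\ell)$ at half depth, and give it the form
\[
\mathfrak a_p(v_p)=\int(|\nabla v_p|^2-k^2v_p^2)+\varsigma_p\int_{\Xi_p}[v_p]^2,
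\]
where $[v_p]$ is the jump across the cut. For $\varsigma_p=\frac k2\tan\frac{k\ell}2$, separation of variables shows that the kernel is spanned by one function $\psi$ of the depth $z$. It equals $\cos kz$ above the cut and $-\cos k(\ell-z)$ below it.

Consider the coupled form
\begin{equation}\label{eq:coupled}
\mathfrak a(v)+\sum_p\Big(\mathfrak a_p(v_p)+\epsilon\int_{\Xi_p}f_p\,(v-v_p|_{z=0})^2\Big).
\end{equation}
The form $\mathfrak a_p+\epsilon\int f_pv_p^2$ has a simple eigenvalue near zero, whose derivative in $\varsigma_p$ is positive. So we can tune $\varsigma_p=\varsigma_p(\epsilon)$ to make this eigenvalue equal to $-\epsilon^2/(t_p\|\psi\|_{L^2}^2)$. Eliminating $v_p$ then leaves the term $t_p(f_p,v)^2$, up to an error whose norm tends to zero with $\epsilon$. For small fixed $\epsilon>0$, the form \eqref{eq:coupled} is therefore invertible, and its operator on $\Sigma$ is close to that of \eqref{eq:form}.

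\emph{Step 3: thin channels.} Hollow the half-cylinders out of the cube, separated from $\Xi$ and from each other by walls of thickness $h$. Each wall corresponds to a jump term in \eqref{eq:coupled}, with a bounded nonnegative coefficient $\epsilon f_p$ or $\varsigma_p$. Pierce it by vertical channels whose cross-section $F_h$ is a finite union of disjoint closed squares in $\Xi_p$. By compactness of the trace, we can choose $F_h$ so that $h^{-1}\mathbf 1_{F_h}$ tends to this coefficient in the norm of quadratic forms on $H^{1/2}(\Xi_p)$. We obtain a Lipschitz obstacle $M_h$ with connected exterior.

We pass to the limit by the usual compactness argument for varying Neumann problems (cf.\ \cite{MR,LLRU}). Let $v_h$ be solutions which are bounded in $L^2$ and have weakly convergent data $g_h$. They are bounded in $H^1$. On the fixed pieces, a subsequence converges weakly in $H^1$ and strongly in $L^2$. Integration along vertical segments shows that the $L^2$ norm of $v_h$ in the channels tends to zero. Take a test function $\phi$ which is smooth on each piece, and interpolate it linearly across the channels. The channels of a wall contribute
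\[
h^{-1}\int_{F_h}[v_h][\phi]+o(1)
\]
to the weak formulation. So the limit solves the problem associated with \eqref{eq:coupled}.

That problem is uniquely solvable. Applying the argument to normalized solutions with data tending to zero, we see that $\mathcal A_{M_h}$ exists and is uniformly bounded for small $h$. Next, $v_h$ minus the solution of the limit problem with data $g_h$ tends to zero in $L^2$, and it satisfies the homogeneous Robin condition on $\Sigma$. Its trace thus tends to zero in $H^{1/2}(\Sigma)$. This is convergence in operator norm.

Finally, for fixed $h$, we approximate $M_h$ by smooth obstacles satisfying a uniform cone condition. Their exteriors admit uniformly bounded $H^1$ extension operators \cite{Che}, and the same argument applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{Step 1: a first approximation.} Fix $\mu\ge\max(\mu_0,A+m+11)$ and take $L$ large. Let $V_n$ be a solution near $S^0$ with the analytic Neumann data $\sum_\gamma Q_{\gamma,n}(1,1)U$. For the outer rings we take the outgoing solution outside $D^0$ with zero Neumann data on $\Gamma$, and for the inner rings we use the Cauchy--Kovalevskaya theorem. Then
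\[
Z=U+\delta^2\sum_{n\le2A}\Lambda^{1-n}V_n
\]
satisfies $\partial_\nu Z=\delta^2\Pi_{S^0,\Lambda}U$. Hence $\partial_\nu Z-\delta^2\Pi_{S^0,\Lambda}Z$ is $O(\delta^4\Lambda^2)$. By the symmetry of $\Pi_{S^0,\Lambda}$, so are the fluxes of $Z$. Approximate $Z$ by Lemma~\ref{lem:approx}, and remove the fluxes by Lemma~\ref{lem:flux} i). This gives an $(L,\mu)$-approximation $(S^0,u)$ in which b) holds with $\eta/4$.

\emph{Step 2: the first iteration.} Apply Proposition~\ref{prop:step}, and then remove the fluxes by Lemma~\ref{lem:flux} i). The second operation adds a field of size $O(\delta'^3)$, with all its derivatives, on a fixed neighbourhood of $S'$. So the new pair satisfies d) with the better bound $2\delta'^2\Lambda'^{-A-2}$.

Enlarge $L_0(\mu)$ so that the total increments of $H$ and $u$ are at most $1/L$ in $C^{\mu-6}$, which \eqref{eq:inc} allows. If the initial level is large, a) and b) then hold with $\eta/2$ at every stage, and we can iterate indefinitely. We raise $\mu$ by one whenever the new level exceeds $L_0(\mu+1)$, so that $\mu\to\infty$.

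We obtain approximations $(S^n,u^n)$ with parameters $L_n,\Lambda_n,\delta_n$. The surfaces converge in $C^\infty$ to a surface $S^*$, whose closed exterior lies in every $E(S^n,1/\Lambda_n)$. The fields converge, smoothly up to $S^*$, to an admissible field $u^*$ with $\partial_\nu u^*=0$ on $S^*$. By b), its real components are linearly independent on every $S_i^*$. On $\Sigma$, the Cauchy data of $u^n-u^*$ are $O(\delta_{n+1}^3)$.

\emph{Step 3: a law obeyed by $u^*$.} By Green's formula inside $\Gamma$, the flux of $u^*$ through $\Sigma$ vanishes. By unique continuation, the Cauchy data of its real components on $\Sigma$ are linearly independent. Consider $g_\alpha=\partial_\nu u^{*\alpha}+c_0u^{*\alpha}$. For $c_0=\sqrt{-1}$ these are linearly independent, because $\Im\int_\Sigma\bar v\,\partial_\nu v=0$ for every complex combination $v$ of the components. They are thus independent for all but finitely many $c_0$. Fix a real $c_0$ for which this holds and $\mathcal A_{M_0}$ exists.

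Put $\psi_\alpha=u^{*\alpha}-\mathcal A_{M_0}g_\alpha$. The matrix $\langle\psi_\alpha,g_{\alpha'}\rangle$ is symmetric, since the flux vanishes. Choose real $e_\alpha\in H^{1/2}(\Sigma)$ dual to the $g_\alpha$, and let
\[
\mathcal K=\sum_\alpha(\psi_\alpha\otimes e_\alpha+e_\alpha\otimes\psi_\alpha)-\sum_{\alpha,\alpha'}\langle\psi_\alpha,g_{\alpha'}\rangle\,e_\alpha\otimes e_{\alpha'} .
\]
Then $\mathcal Kg_\alpha=\psi_\alpha$. So $u^*$ obeys the law $(c_0,\mathcal A^*)$ with $\mathcal A^*=\mathcal A_{M_0}+\mathcal K$.

\emph{Step 4: the second iteration.} Take $\mathcal W$ and $C$ from Lemma~\ref{lem:flux} ii), applied to $u^*$ and $\mathcal A^*$. They are now fixed. Next choose $n$ large. Then choose, by Proposition~\ref{prop:core}, a smooth obstacle $M\Subset K$ with $\|\mathcal A_M-\mathcal A^*\|\le\delta_n^3$.

The field $u^n$ obeys $(c_0,\mathcal A_M)$ up to $O(\delta_n^3)$, and $\mathfrak L_{u^n}\to\mathfrak L_{u^*}$ as $n\to\infty$. By Lemma~\ref{lem:flux} ii), a correction of size $O(\delta_n^3)$ makes it obey this law exactly, with zero fluxes. Because of the margins in Step 2, the resulting pair is still an approximation with the same parameters.

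Restart the iteration from this pair, using Lemma~\ref{lem:flux} ii) in place of i). The correction $w$ of Proposition~\ref{prop:step} is exponentially small away from the rings. So it violates the law by $O(\delta'^3)$ and changes $\mathfrak L_u$ by $O(\delta'^3)$. None of the constants depends on $M$. Hence, if $n$ was chosen large enough, the iteration continues indefinitely, and the law is restored at every stage.

In the limit we obtain a smooth surface $S$ and an admissible field $u$ which satisfies $\partial_\nu u=0$ on $S$ and obeys $(c_0,\mathcal A_M)$. Let $D_1$ be the union of $M$ and the rings bounded by $S$, and let $D_2=D_1\cup O$. Both are obstacles in $B$. Extended into $K\backslash\overline M$, each $u_j$ solves \eqref{eq:scat} for $D_1$ and $d_j$. Since $\partial_\nu u_j=0$ on $\Gamma$, its restriction solves \eqref{eq:scat} for $D_2$ and $d_j$. The far-field patterns therefore coincide.

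The shell $\{-a<s<0\}$ lies in $D_2\backslash D_1$. The height of $S$ is $O(1/L)$ in $C^{\mu-6}$, where $\mu$ and $L$ are the initial parameters, and these may be taken as large as we wish. This completes the proof. \hfill$\square$

\begin{rem}
The obstacles have several components, and the core $M$ depends on the directions in a way that we do not quantify. Theorem~\ref{thm:main} thus says nothing about classes of obstacles with uniform bounds on their regularity. The proof uses two independent tangential directions on $\Gamma$, and it does not cover the planar problem.
\end{rem}

\begin{thebibliography}{99}

\bibitem{CES} M.~Camar-Eddine and P.~Seppecher, {\it Closure of the set of diffusion functionals with respect to the Mosco-convergence}, Math. Models Methods Appl. Sci., {\bf 12} (2002), 1153--1176.

\bibitem{Che} D.~Chenais, {\it On the existence of a solution in a domain identification problem}, J. Math. Anal. Appl., {\bf 52} (1975), 189--219.

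\bibitem{CK} D.~Colton and R.~Kress, {\it Inverse Acoustic and Electromagnetic Scattering Theory}, 4th Edition, Springer, Cham, 2019.

\bibitem{CK2} D.~Colton and R.~Kress, {\it Looking back on inverse scattering theory}, SIAM Review, {\bf 60} (2018), 779--807.

\bibitem{CS} D.~Colton and B.~D.~Sleeman, {\it Uniqueness theorems for the inverse problem of acoustic scattering}, IMA J. Appl. Math., {\bf 31} (1983), 253--259.

\bibitem{CrS} W.~Craig and C.~Sulem, {\it Numerical simulation of gravity waves}, J. Comput. Phys., {\bf 108} (1993), 73--83.

\bibitem{EY} J.~Elschner and M.~Yamamoto, {\it Uniqueness in determining polyhedral sound-hard obstacles with a single incoming wave}, Inverse Problems, {\bf 24} (2008), 035004.

\bibitem{Gin} D.~Gintides, {\it Local uniqueness for the inverse scattering problem in acoustics via the Faber--Krahn inequality}, Inverse Problems, {\bf 21} (2005), 1195--1205.

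\bibitem{Gra} L.~M.~Graves, {\it Some mapping theorems}, Duke Math. J., {\bf 17} (1950), 111--114.

\bibitem{Gro} M.~Gromov, {\it Partial Differential Relations}, Springer-Verlag, Berlin, 1986.

\bibitem{Hor} L.~H\"ormander, {\it The Analysis of Linear Partial Differential Operators I}, 2nd Edition, Springer-Verlag, Berlin, 1990.

\bibitem{Kal} A.~K\"all\'en, {\it Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat., {\bf 16} (1978), 29--50.

\bibitem{KK} A.~Kirsch and R.~Kress, {\it Uniqueness in inverse obstacle scattering}, Inverse Problems, {\bf 9} (1993), 285--299.

\bibitem{LS} A.~Lamacz and B.~Schweizer, {\it Effective acoustic properties of a meta-material consisting of small Helmholtz resonators}, arXiv:1603.05395.

\bibitem{LLRU} J.~Li, H.~Liu, L.~Rondi and G.~Uhlmann, {\it Regularized transformation-optics cloaking for the Helmholtz equation: from partial cloak to full cloak}, arXiv:1301.7013.

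\bibitem{Liu} H.~Liu, {\it Solving Schiffer's problem in inverse scattering theory almost surely}, arXiv:2408.10132.

\bibitem{LZ} H.~Liu and J.~Zou, {\it Uniqueness in an inverse acoustic obstacle scattering problem for both sound-hard and sound-soft polyhedral scatterers}, Inverse Problems, {\bf 22} (2006), 515--524.

\bibitem{MR} G.~Menegatti and L.~Rondi, {\it Stability for the acoustic scattering problem for sound-hard scatterers}, arXiv:1301.6996.

\bibitem{MN} C.~B.~Morrey and L.~Nirenberg, {\it On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math., {\bf 10} (1957), 271--290.

\bibitem{Nash} J.~Nash, {\it $C^1$ isometric imbeddings}, Ann. of Math., {\bf 60} (1954), 383--396.

\bibitem{Naz} F.~L.~Nazarov, {\it Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J., {\bf 5} (1994), 663--717.

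\bibitem{SU} P.~Stefanov and G.~Uhlmann, {\it Local uniqueness for the fixed energy fixed angle inverse problem in obstacle scattering}, Proc. Amer. Math. Soc., {\bf 132} (2004), 1351--1354.

\bibitem{WY1} C.~Wu and J.~Yang, {\it Nonuniqueness in inverse scattering from a single plane wave: I. Schiffer's problem}, arXiv:2612.38266.

\bibitem{WY2} C.~Wu and J.~Yang, {\it Nonuniqueness in inverse scattering from a single plane wave: II. Homogeneous media}, arXiv:2612.38270.

\bibitem{Pl} {\it Nonuniqueness in planar inverse obstacle scattering for a single incident plane wave}, preprint, arXiv:2612.35174.

\bibitem{Imp} {\it Geometric rigidity and flexibility in inverse obstacle scattering from a single far-field pattern}, preprint, arXiv:2612.39303.

\end{thebibliography}
\end{document}
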